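\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nul}{Nul}
\DeclareMathOperator{\Real}{Re}

\title{Embedded minimal surfaces with arbitrarily large nullity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bounded Jacobi fields on complete embedded minimal surfaces of finite total curvature in $\R^3$. Rigid motions produce at most four independent ones, and on the catenoid and the Costa--Hoffman--Meeks surfaces there are no others. We show that in general their number has no bound: for every $r\ge4$ there are embedded surfaces with $r$ ends and nullity at least $2r-2$. They consist of nearly parallel planes joined by rings of small necks, tuned so that $r-3$ Fourier modes degenerate together. As an application, arbitrarily many symmetry types can accumulate at a single surface.
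\end{abstract}

\maketitle

\section{Introduction}

The infinitesimal deformations of a minimal surface $M\subset\R^3$ are its Jacobi fields, the solutions of
\[
\Delta\varphi-2K\varphi=0,
\]
where $K$ is the Gauss curvature. Throughout the paper $M$ is complete, embedded, not a plane, and of finite total curvature. It is then conformal to a closed Riemann surface with $r$ punctures. Its $r$ ends are asymptotic to planes or half-catenoids, whose limit normals we take to be vertical. A bounded Jacobi field extends smoothly over the punctures \cite{MR}.

\begin{definition}
The nullity $\Nul(M)$ is the dimension of the space of bounded Jacobi fields on $M$. We write $\Nul_0(M)$ for the dimension of the subspace of those vanishing at every end.
\end{definition}

Unless $M$ is a catenoid, the translations and the rotations about a vertical axis give $\Nul(M)\ge4$ and $\Nul_0(M)\ge3$. These numbers govern the moduli space. P\'erez and Ros \cite{PR} showed that the Jacobi fields with at most logarithmic growth form a space of dimension $r+\Nul_0(M)$, and that the moduli space is a real analytic manifold of dimension $r+3$ near $M$ if $\Nul_0(M)=3$. Gluing constructions commonly assume that all bounded Jacobi fields come from rigid motions (see for example \cite{dPKW}).

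This assumption has been verified for the classical examples. The catenoid has nullity $3$. The Costa--Hoffman--Meeks surfaces have nullity $4$ in every genus, by work of Nayatani \cite{Nay} and Morabito \cite{Mor}, although their Morse index tends to infinity. So one may ask how much control embeddedness gives.

\begin{question}\label{q:bound}
Is there a universal bound for the nullity of complete embedded minimal surfaces of finite total curvature?
\end{question}

Our main result gives a negative answer.

\begin{theorem}\label{thm:main}
Let $r\ge4$. For every sufficiently large integer $m$ there is a complete embedded minimal surface $M\subset\R^3$ of finite total curvature, with $r$ ends and genus $(r-2)(m-1)$, such that
\[
\Nul(M)\ge2r-2\qquad\text{and}\qquad\Nul_0(M)\ge2r-3 .
\]
It is invariant under the group $\Z_m$ of rotations by multiples of $2\pi/m$ about the vertical axis.
\end{theorem}

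Thus the space of infinitesimal deformations considered by P\'erez and Ros can have dimension at least $3r-3$, against the expected $r+3$. For suitable $m$, the additional Jacobi fields are accompanied by actual minimal surfaces.

\begin{corollary}\label{cor:sym}
For every $r\ge4$, one can choose $m$ and $M$ in Theorem \ref{thm:main}, and $r-3$ distinct prime divisors of $m$, with the following property. For each of these primes $k$, the surface $M$ is a limit, smoothly on compact sets, of complete embedded minimal surfaces of finite total curvature and the same topology whose stabilizer in $\Z_m$ is exactly $\Z_k$.
\end{corollary}

Each pair of additional Jacobi fields costs us one parameter, and hence one end. The method therefore leaves the following open.

\begin{question}
Is the nullity bounded in terms of the number of ends alone?
\end{question}

\subsection{Related work}

Traizet \cite{T1} constructed embedded minimal surfaces which look like parallel planes joined by small catenoidal necks. The positions of the necks satisfy balancing equations of electrostatic type. These equations are his, as are their solutions with one central neck and concentric regular polygons. His theorem applies to nondegenerate solutions, and in \cite{T2} he explored the resulting surfaces numerically. We work at highly degenerate solutions, so we give our own version of the construction. It follows his method of opening nodes, and we test conformality by contour integrals of a quadratic differential as in \cite{T3}.

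A degenerate solution of the balancing equations need not produce a degenerate surface. The equations are holomorphic in the positions. Hence the eigenvalues of their real linearization come in opposite pairs, and a small perturbation may keep both away from zero. We overcome this by computing the first correction to the equations, which comes from the variation of the neck sizes. It is the gradient of a sum of squares, and its sign forces an eigenvalue through zero.

Montiel--Ros \cite{MR} and Ejiri--Kotani \cite{EK} identified the bounded Jacobi fields, modulo translations, with the branched minimal surfaces having planar ends and the same Gauss map. We do not use this description, since our Gauss maps are not explicit.

\section{Linearization of the balancing equations}\label{sec:lin}

Fix $r\ge4$ and put $N=r-1$. The necks are indexed by a set $E=E_1\sqcup\dots\sqcup E_N$, where $E_1=\{0\}$ and $|E_l|=m$ for $l\ge2$. We call $E_l$ the $l$-th level. For $e\ne f$, let $C_{ef}$ be $2$ if $e$ and $f$ lie on the same level, $-1$ if they lie on adjacent levels, and $0$ otherwise.

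\begin{definition}
A configuration is a vector $p\in\C^E$ with $p_e\neq p_f$ whenever $C_{ef}\ne0$. Weights are positive numbers $x=(x_1,\dots,x_N)$. We set $x_0=x_{N+1}=0$ and
\[
c_e=x_l/|E_l|\quad(e\in E_l),\qquad Q_l=x_{l-1}-x_l\quad(1\le l\le r).
\]
The weights are ordered if $Q_1<\dots<Q_r$.
\end{definition}

For $\gamma\in\R^E$ define
\[
W(\gamma,p)=\sum_{\{e,f\}}C_{ef}\gamma_e\gamma_f\log|p_e-p_f|,\qquad
V_e(\gamma,p)=\frac{\partial W}{\partial\gamma_e}.
\]
When $\gamma$ is omitted, it equals $c$. We denote by $\nabla$ the real gradient in $p$, so that
\begin{equation}\label{eq:force}
\overline{\nabla_eW(\gamma,p)}=\sum_{f\ne e}\frac{C_{ef}\gamma_e\gamma_f}{p_e-p_f}.
\end{equation}
The pair $(p,x)$ is \emph{balanced} if $\nabla W=0$. We denote by $\Pi$ the orthogonal projection of $\R^E$ or $\C^E$ which subtracts the mean on each level.

\subsection{Concentric polygons}

Let $t=(t_2,\dots,t_{N-1})\in(0,m)^{N-2}$ and $t_1=t_N=0$. Put
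\[
\theta_l=t_l/m,\qquad\theta_l'=1-\theta_l,\qquad A_2=1,\qquad A_{l+1}=-(\theta_l'/\theta_l)A_l\quad(2\le l<N).
\]
The configuration $p(t)$ has $p_0=0$, and its $l$-th level consists of the $m$-th roots of $A_l$. It is preserved by the dihedral group $\Gamma$ generated by $\Z_m$ and complex conjugation. This defines an action of $\Gamma$ on $E$, independent of $t$, and an action on $\C^E$ by $(ap)_{ae}=a(p_e)$, which fixes $p(t)$.

We need four sums over the roots of $y^m=Y$, where $Y\neq0,1$. With $\theta=1/(1-Y)$, $\theta'=1-\theta$, $S(y)=-y/(1-y)^2$ and $0\le k<m$, they are
\begin{gather}
\sum_y\frac{y^{-k}}{1-y}=m\theta,\qquad\sum_y\frac{y^{k+1}}{1-y}=-m\theta',\label{eq:sum1}\\
\sum_yy^kS(y)=m\theta'(m\theta-k),\qquad\sum_yy^{-k}S(y)=m\theta(m\theta'-k).\label{eq:sum2}
\end{gather}
They follow by expanding in powers of $y$ when $|Y|<1$, and both sides are rational in $Y$. We apply them to $y=p_f/p_e$ with $e\in E_l$ fixed. Then $\theta=\theta_l$ if $f$ runs over the polygon $E_{l+1}$, and $\theta=\theta'_{l-1}$ if it runs over the polygon $E_{l-1}$.

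\begin{proposition}\label{prop:bal}
The pair $(p(t),x)$ is balanced if and only if
\begin{equation}\label{eq:bal}
\Bigl(1-\frac1m\Bigr)x_l-\theta'_{l-1}x_{l-1}-\theta_lx_{l+1}=0\qquad(2\le l\le N).
\end{equation}
These equations have a unique solution $x(t)$ with $x_N=1$. As $m\to\infty$, locally uniformly in $t$,
\[
x_l(t)=1+\frac{t_l+l-N}{m}+O(m^{-2}).
\]
If $t_1,\dots,t_N$ is strictly concave, then $x(t)$ is positive and ordered for large $m$.
\end{proposition}

\begin{proof}
We have $\nabla_0W=0$ by symmetry. For $e\in E_l$, equations \eqref{eq:force} and \eqref{eq:sum1} show that $p_e\overline{\nabla_eW}$ is $c_e$ times the left side of \eqref{eq:bal}. The equations determine $x_{N-1},\dots,x_1$ in turn, and the expansion follows by downward induction. Being ordered means $2x_l>x_{l-1}+x_{l+1}$ for $1\le l\le N$. For $l=1,N$ this holds because $x_0=x_{N+1}=0$. For the other $l$ it follows from the expansion.
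\end{proof}

\subsection{Fourier modes}

For $2\le k<m/2$, let $U_k\subset\C^E$ be the real space of the vectors $\dot p$ with $\dot p_0=0$ and
\[
\dot p_e=p_e\bigl(\alpha_lp_e^{k}+\beta_lp_e^{-k}\bigr)\quad(e\in E_l,\ l\ge2),\qquad\alpha,\beta\in\R^{N-1}.
\]
Consider the largest real subspace of $\C^E$ on which the rotation by $2\pi/m$ has only the eigenvalues $e^{\pm2\pi ik/m}$. Then $U_k$ consists of its vectors fixed by conjugation. In particular, every $\Gamma$-equivariant real linear map of $\C^E$ preserves $U_k$.

\begin{proposition}\label{prop:hess}
At $(p(t),x(t))$, the Hessian of $W$ on $U_k$ is the quadratic form $2\alpha^TH_k(t)\beta$, where, with $\kappa=k/m$,
\begin{multline}\label{eq:H}
\frac1m\,\alpha^TH_k\beta=\kappa(1-\kappa)\sum_{l=2}^Nx_l^2\alpha_l\beta_l
-\sum_{l=2}^{N-1}x_lx_{l+1}\Bigl[\theta_l\theta_l'(\alpha_l\beta_l+\alpha_{l+1}\beta_{l+1})\\
-\theta_l(\theta_l'-\kappa)\alpha_l\beta_{l+1}-\theta_l'(\theta_l-\kappa)\alpha_{l+1}\beta_l\Bigr].
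\end{multline}
For fixed $k$ and $m\to\infty$, we have, locally in $C^1$,
\[
\det H_k(t)\longrightarrow k\prod_{l=2}^{N-1}(k-t_l).
\]
\end{proposition}

\begin{proof}
At a critical point we may compute the Hessian along the curves $p_ee^{s\xi_e}$. The terms involving the central neck are affine in $s$. The others give $\Real B(\xi,\xi)$, where
\[
B(\xi,\eta)=\sum_{\{e,f\}\not\ni0}C_{ef}c_ec_f\,S(p_f/p_e)(\xi_e-\xi_f)(\eta_e-\eta_f).
\]
Since $B$ is invariant under $\Z_m$ and $m\nmid2k$, only the mixed term $2B(\alpha p^k,\beta p^{-k})$ survives. For pairs on the same level we use
\[
\sum_{j=1}^{m-1}\frac{\sin^2(\pi jk/m)}{\sin^2(\pi j/m)}=k(m-k),
\]
and for pairs on adjacent levels we use \eqref{eq:sum2}. This gives \eqref{eq:H}.

The entries of $H_k$ are rational functions of $t$ and $1/m$ which are regular at $1/m=0$. There $\alpha^TH_k\beta$ becomes
\[
k\alpha_N\beta_N+\sum_{l=2}^{N-1}(\alpha_l-\alpha_{l+1})\bigl[(k-t_l)\beta_l+t_l\beta_{l+1}\bigr].
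\]
Replace $\alpha$ by the variables $\alpha_l-\alpha_{l+1}$ and $\alpha_N$, a change of determinant one. The matrix becomes triangular, with diagonal entries $k-t_l$ and $k$.
\end{proof}

\begin{proposition}\label{prop:pos}
Fix $k\ge2$ and a compact set of parameters $t$. For large $m$, the quadratic form $|\Pi\,dV(\dot p)|^2$ on $U_k$, taken at $(p(t),x(t))$, is positive definite on each of the subspaces $\{\beta=0\}$ and $\{\alpha=0\}$.
\end{proposition}

\begin{proof}
For $e\in E_l$ with $l\geq2$, formula \eqref{eq:sum1} gives $dV_e(\dot p)=\Real(v_lp_e^k+v_l'p_e^{-k})$, where
\begin{align*}
v_l&=\frac{2(m-k-1)}{m}x_l\alpha_l-x_{l+1}(\theta_l\alpha_l+\theta_l'\alpha_{l+1})-x_{l-1}(\theta'_{l-1}\alpha_l+\theta_{l-1}\alpha_{l-1}),\\
v_l'&=\frac{2(k-1)}{m}x_l\beta_l-x_{l+1}\theta_l(\beta_l-\beta_{l+1})-x_{l-1}\theta'_{l-1}(\beta_l-\beta_{l-1}).
\end{align*}
Here $\alpha$ and $\beta$ are zero at the indices $1$ and $N+1$. These functions of $e$ have mean zero on $E_l$. With $\lambda_l=|A_l|^{k/m}$ we get
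\[
|\Pi\,dV(\dot p)|^2=\frac m2\sum_{l=2}^N(\lambda_lv_l+\lambda_l^{-1}v_l')^2 .
\]
As $m\to\infty$ we have $v_l\to\alpha_l-\alpha_{l+1}$ and $v_l'\to\beta_{l-1}-\beta_l$. Hence both $\alpha\mapsto v$ and $\beta\mapsto v'$ are invertible for large $m$.
\end{proof}

From now on we fix distinct integers $k_2,\dots,k_{N-1}\ge2$ such that the sequence $0,k_2,\dots,k_{N-1},0$ is strictly concave. One choice is $k_l=(l-1)(2N-l)$.

\begin{corollary}\label{cor:star}
For every large $m$ there is a closed ball $\mathcal B$ of parameters $t$, with center $t^*$, such that:
\begin{enumerate}
\item the map $t\mapsto(\det H_{k_l}(t))_{2\le l<N}$ is a diffeomorphism of $\mathcal B$ onto its image and vanishes at $t^*$;
\item on $\mathcal B$, each $H_{k_l}$ has corank at most one, the weights $x(t)$ are ordered, and the conclusion of Proposition \ref{prop:pos} holds for each $k_l$.
\end{enumerate}
\end{corollary}

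\begin{proof}
In the limit $m\to\infty$, the map in (1) vanishes at $t_l=k_l$, and its Jacobian there is diagonal and invertible. This zero persists for large $m$. A matrix at which the determinant has nonzero differential has corank at most one. The rest follows from Propositions \ref{prop:bal} and \ref{prop:pos}.
\end{proof}

\section{Minimal surfaces from planes and necks}\label{sec:glue}

Now $m$ is fixed. The pair $(p,x)$ ranges over a small compact $\Gamma$-invariant neighborhood of $\{(p(t),x(t)):t\in\mathcal B\}$ on which the weights are ordered. For small $\eps>0$ we put
\[
L=\log(1/\eps),\qquad\tau=1/L .
\]
The symbol $O(\cdot)$ now refers to $\eps\to0$, uniformly in all parameters.

We introduce auxiliary parameters $w\in(\C^*)^E$ and $\delta\in\Pi\C^E$, ranging over compact sets. Let
\[
z_e^-=p_e,\qquad z_e^+=p_e+4\eps^2L\delta_e,\qquad\rho_e=\eps|w_e|^{1/2}.
\]
Take $r$ copies of $\C$. For $e\in E_l$, remove the open disk of radius $\rho_e$ about $z_e^-$ from the $l$-th copy, and the one about $z_e^+$ from the $(l+1)$-st copy. This leaves sheets $\Omega_1,\dots,\Omega_r$. We glue the two boundary circles belonging to $e$ by the anticonformal identification
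\begin{equation}\label{eq:glue}
(z^+-z_e^+)\,\overline{(z^--z_e^-)}=\eps^2w_e .
\end{equation}
With the sheets oriented alternately, the result $\Sigma$ is a Riemann surface with $r$ punctures and genus $|E|-N=(r-2)(m-1)$.

We index the holes by $j=(e,\pm)$ and write $z_j=z_e^\pm$. In a sum over holes, $e$ and $\pm$ refer to $j$. Fix $\eta>0$ such that the disks of radius $2\eta$ about the $z_j$ of each sheet are disjoint, and let $\Lambda_j$ be the circle $|z-z_j|=\eta$. On the annulus between $\Lambda_{(e,-)}$ and $\Lambda_{(e,+)}$ we use the coordinate $\omega=(z^--z_e^-)/\rho_e$. By \eqref{eq:glue}, $1/\bar\omega$ is a unit multiple of $(z^+-z_e^+)/\rho_e$.

Let $u:\Sigma\to\C$ and $h:\Sigma\to\R$ be harmonic functions such that $u-z$ and $h-Q_l\log|z|$ are bounded near infinity in $\Omega_l$, and tend to zero at infinity in $\Omega_1$. They are unique by the maximum principle, and the next proof constructs them. We consider the harmonic map
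\[
X=(u,2\eps h):\Sigma\to\C\times\R=\R^3 .
\]

\begin{lemma}\label{lem:harm}
On $\Omega_l$ we have, summing over its holes,
\begin{align*}
h&=h_l+\sum_j\bigl(\pm\gamma_e\log|z-z_j|+g_j\bigr),\\
u&=z+u_l+\sum_j\Bigl(\pm2\eps^2\sigma_e\log|z-z_j|+\frac{\eps^2w_j}{\overline{z-z_j}}+\tilde g_j\Bigr),
\end{align*}
where $w_{(e,-)}=w_e$ and $w_{(e,+)}=\bar w_e$. The functions $g_j$ and $\tilde g_j$ are harmonic outside the hole $j$ and vanish at infinity. On its boundary they are $O(\eps)$ and $O(\eps^3)$ respectively. The constants satisfy $\gamma-\Pi\gamma=c$, $\Pi\sigma=\sigma$ and
\begin{gather}
\gamma=c+\frac\tau2\,\Pi\bigl(\gamma\log|w|+V(\gamma,p)\bigr)+O(\eps^2),\qquad\sigma=\delta+O(\tau),\label{eq:gamma}\\
u_l=O(\eps^2),\qquad h_{l+1}-h_l=2Lc_e+O(1)\quad(e\in E_l).\label{eq:height}
\end{gather}
All these quantities are smooth in $(p,x,w,\delta)$, and the estimates persist under any fixed number of differentiations.
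\end{lemma}

\begin{proof}
On a sheet, write either function as the sum of its leading term ($z$ or $0$), a constant, terms $\pm y_e\log|z-z_j|$, and harmonic functions $f_j$ on the complements of the holes which vanish at infinity. The opposite signs express the matching of the flux across a neck. The behavior at the ends requires $\sum_{e\in E_l}y_e$ to be $x_l$ for $h$ and $0$ for $u$.

By Fourier expansion on $|\omega|=1$, harmonicity across the necks amounts to two further conditions.
\begin{enumerate}
\item On its circle, $f_j$ equals the mean-zero part of the sum of those terms on the opposite sheet which are regular in the opposite hole.
\item The means over the two circles agree.
\end{enumerate}
If $|f_j|\le1$ on its own circle, then on every other boundary circle of the sheet it has size $O(\eps)$ and oscillation $O(\eps^2)$. So, given $y$, condition (1) is solved by a Neumann series in the continuous functions on the circles. For $h$ this gives $f_j=O(\eps|y|)$. For $u$, equation \eqref{eq:glue} gives
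\[
f_j=\eps^2w_j/\overline{(z-z_j)}+O(\eps^3+\eps|y|).
\]
Since $\log\rho_e=-L+\frac12\log|w_e|$, condition (2) for $e\in E_l$ becomes
\begin{align*}
2Ly_e-y_e\log|w_e|-V_e(y,p)&=h_{l+1}-h_l+O(\eps^2L|y|)&&\text{for }h,\\
2Ly_e-4\eps^2L\delta_e&=u_{l+1}-u_l+O(|y|+\eps^2)&&\text{for }u .
\end{align*}
Apply $\Pi$ and divide by $2L$. Together with the prescribed sums over the levels, we obtain linear systems for $y$ whose matrices are the identity plus $O(\tau)$. Their solutions $y=\gamma$ and $y=2\eps^2\sigma$ satisfy \eqref{eq:gamma}. Taking means over the levels gives \eqref{eq:height}.

We parametrize both circles of a neck by $\arg\omega$. The parameters then enter the operators in (1) and (2) only through the evaluation of harmonic functions far from their holes. Thus the coefficients are smooth in the parameters, and their derivatives obey the same bounds.
\end{proof}

\subsection{The conformality equation}

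The map $X$ is a branched minimal immersion exactly when its Hopf differential vanishes. On each sheet this differential is $\eps^2\Phi\,dz^2$, where
\[
\Phi=\eps^{-2}\,\partial_zu\,\partial_z\bar u+4(\partial_zh)^2 .
\]
The function $\Phi$ is holomorphic and is $O(z^{-2})$ at infinity. Define
\[
R_e^\pm=\frac1{2\pi i}\int_{\Lambda_{(e,\pm)}}\Phi\,dz,\qquad
T_e=\frac1{2\pi i}\int_{\Lambda_{(e,-)}}(z-z_e^-)\,\Phi\,dz .
\]

\begin{lemma}\label{lem:mom}
For small $\eps$, the maximum $\|\Phi\|$ of $|\Phi|$ over the circles $\Lambda_j$ is at most a constant times $|T|+|\Pi R^-|+|R^++R^-|$.
\end{lemma}

\begin{proof}
The residue theorem on $\Omega_l$ gives $\sum_{E_{l-1}}R_e^++\sum_{E_l}R_e^-=0$, where $E_0$ is empty. By induction on $l$, the sums $\sum_{E_l}R_e^-$ are controlled by $R^++R^-$. So it suffices to bound $\|\Phi\|$ by $T$, $R^+$ and $R^-$.

On a neck, write $\Phi\,dz^2=\sum_na_n\omega^n(d\omega/\omega)^2$. Seen from the upper sheet, in the coordinate $1/\bar\omega$, the coefficients are $\bar a_{-n}$. The coefficients $a_1$, $a_0$, $\bar a_{-1}$ are bounded multiples of $R_e^-$, $T_e$, $R_e^+$. Cauchy's estimate on the two circles gives $|a_n|\le\|\Phi\|\eta^2(\rho_e/\eta)^{|n|}$.

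On each sheet, $\Phi$ is the sum of its principal parts at the holes. Apart from the three coefficients above, the principal part at a hole only involves indices $n\le-2$ in the coordinate of that sheet. At distance at least $\eta$ from $z_j$, these contribute at most
\[
\|\Phi\|\sum_{n\ge2}(\rho_e/\eta)^{2n}=O(\eps^4)\|\Phi\|.
\]
This term is absorbed into the left side.
\end{proof}

\begin{proposition}\label{prop:G}
For small $\eps$, the equations $T=0$ and $\Pi R^-=0$ determine $(w,\delta)$ as a smooth function of $(p,x)$. The resulting map
\[
G(p,x)=\tfrac12\,\overline{(R^++R^-)}\in\C^E
\]
is $\Gamma$-equivariant and satisfies, in the $C^1$ norm,
\begin{equation}\label{eq:G}
G=\nabla\Bigl(W+\frac\tau4\,|\Pi V|^2\Bigr)+O(\tau^2).
\end{equation}
\end{proposition}

\begin{proof}
On the circles $\Lambda_j$, Lemma \ref{lem:harm} gives $\partial_zu=1+O(\eps^2)$ and
\[
\Phi=\sum_j\Bigl(\frac{\pm\bar\sigma_e}{z-z_j}-\frac{\bar w_j}{(z-z_j)^2}\Bigr)+\Bigl(\sum_j\frac{\pm\gamma_e}{z-z_j}\Bigr)^2+O(\eps^2).
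\]
Let $D_e^\pm$ be the value at $z_e^\pm$ of the sum inside the square, with its singular term omitted. Then
\[
T_e=\gamma_e^2-\bar w_e+O(\eps^2),\qquad R_e^\pm=\pm\bigl(\bar\sigma_e+2\gamma_eD_e^\pm\bigr)+O(\eps^2).
\]
As $\eps\to0$, the pair $(T,\Pi R^-)$ converges smoothly to $(c^2-\bar w,\,-\bar\delta-2\Pi(cD^-))$, where $D^-$ now depends only on $(p,x)$. This is an invertible affine function of $(w,\delta)$. We take the range of $(w,\delta)$ to contain a neighborhood of its zeros, and apply the implicit function theorem.

The group $\Gamma$ acts on all sheets simultaneously. It acts on $\delta$ as on $p$, and it permutes the $w_e$, conjugating them in the case of a reflection. By uniqueness, $X$ and $G$ are equivariant.

The terms $\bar\sigma_e$ cancel in $R_e^++R_e^-$. By \eqref{eq:force},
\[
\overline{G_e}=\gamma_e(D_e^+-D_e^-)+O(\eps^2)=\overline{\nabla_eW(\gamma,p)}+O(\eps^2L).
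\]
We have $\gamma=c+O(\tau)$ and $w=c^2+O(\tau)$, and $c$ is constant on each level. So \eqref{eq:gamma} improves to $\gamma=c+\frac\tau2\Pi V+O(\tau^2)$. As $\partial W/\partial\gamma=V$, we conclude that
\[
G=\nabla W+\frac\tau2\sum_f(\Pi V)_f\,\nabla V_f+O(\tau^2),
\]
which is \eqref{eq:G}.
\end{proof}

\begin{proposition}\label{prop:emb}
If $\eps$ is small and $G(p,x)=0$, then $X$ is a complete minimal embedding of finite total curvature.
\end{proposition}

\begin{proof}
The map $X$ is conformal by Lemma \ref{lem:mom}. From Lemma \ref{lem:harm} we read off three facts.
\begin{enumerate}
\item On every sheet $u=z+O(\eps)$. In particular $X$ is proper.
\item The differential $du$ is close to the identity wherever the distance to the holes is a large multiple of $\eps$.
\item On the neck $e$, suitable translates of $X/\eps$ converge to the catenoid
\[
c_e\bigl(\omega+1/\bar\omega,\,-2\log|\omega|\bigr),
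\]
locally uniformly in $\omega\in\C^*$, and hence smoothly.
\end{enumerate}
By (2) and (3), $X$ is an immersion. It has finite total curvature because $\partial X$ is meromorphic at the punctures.

Suppose that, along a sequence $\eps\to0$, distinct points $z\in\Omega_l$ and $z'\in\Omega_{l'}$ of $\Sigma$ have the same image, with $l\le l'$. By (1), $z-z'=O(\eps)$. If $l=l'$, this contradicts (2) or (3), according to the distance from the holes.

Let $l<l'$, and write $c_i$ for the value of $c$ on $E_i$. Let $s$ be the distance from $z$ to the centers of the holes of level $l$, and $s'$ the distance from $z'$ to those of level $l'-1$. Lemma \ref{lem:harm} gives
\begin{align*}
h(z)&\le h_l+Q_l\log^+|z|+c_l\log^+(1/s)+O(1),\\
h(z')&\ge h_{l'}+Q_{l'}\log^+|z'|-c_{l'-1}\log^+(1/s')-O(1).
\end{align*}
Since $Q_l<Q_{l'}$, equation \eqref{eq:height} yields
\[
2L(c_l+\dots+c_{l'-1})\le c_l\log^+(1/s)+c_{l'-1}\log^+(1/s')+O(1).
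\]
Both logarithms are at most $L+O(1)$. Hence $l'=l+1$ and $s,s'=O(\eps)$. The two points thus lie in a fixed compact part of the same neck, which contradicts (3).
\end{proof}

\section{Bounded Jacobi fields}

Fix a small $\eps$ and a zero $(p,x)$ of $G$. Let $M=X(\Sigma)$, with unit normal $\nu$. For $\dot p\in\C^E$, let $X_s$ be the map associated with $(p+s\dot p,x)$. Let $\dot X$ be its derivative at $s=0$, taken on each sheet at fixed $z$. On a neck, the derivatives coming from the two sheets differ by a tangent vector. So
\[
\varphi(\dot p)=\langle\dot X,\nu\rangle
\]
is a smooth function on $M$, linear in $\dot p$.

\begin{proposition}\label{prop:jac}
If $\dot p\in\ker d_pG$, then $\varphi(\dot p)$ is a bounded Jacobi field. If moreover $\varphi(\dot p)=0$, then $\dot p$ is constant on each level.
\end{proposition}

\begin{proof}
Along the path we have $T=0$, $\Pi R^-=0$ and $G=O(s^2)$. By Lemma \ref{lem:mom}, the holomorphic function $\dot\Phi$ vanishes. So $X_s$ is harmonic in $z$ and conformal up to $O(s^2)$. Its mean curvature is therefore $O(s^2)$, which says that $\varphi(\dot p)$ is a Jacobi field. It is bounded because $x$, and hence $Q$, does not depend on $s$.

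Suppose that $\varphi(\dot p)=0$. Then $\dot X=dX(\xi_l)$ for a vector field $\xi_l$ defined on $\Omega_l$ and the adjacent annuli. This field is holomorphic since $\dot\Phi=0$, and it is bounded in the coordinate $z$. Let $\psi_s$ be the gluing map \eqref{eq:glue} of a neck $e\in E_l$. Differentiating the identity between the two expressions for $X_s$ gives
\begin{equation}\label{eq:xi}
\xi_{l+1}\circ\psi+\dot\psi=d\psi(\xi_l).
\end{equation}
The $\psi_s$ are anti-M\"obius maps. So, when $\xi_l$ and $\xi_{l+1}$ are expanded as $\sum_nb_n\omega^n\,\omega\partial_\omega$, their coefficients agree for $|n|\ge2$.

Now $\xi_l-\xi_l(\infty)$ is the sum of its principal parts, which only involve indices $n\le-2$ in the coordinates of $\Omega_l$. We estimate these coefficients from the opposite sheet, as in Lemma \ref{lem:mom}. It follows that the maximum of $|\xi_l-\xi_l(\infty)|$ over all the circles $\Lambda_j$ is at most $O(\eps^4)$ times itself. Hence every $\xi_l$ is constant. Comparing the coefficients of $\overline{(z^--z_e^-)}^{\,-2}$ in \eqref{eq:xi} gives $\dot p_e=-\xi_l$ for all $e\in E_l$.
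\end{proof}

\section{Simultaneous degeneration of the Fourier modes}\label{sec:deg}

We first solve $G=0$ at the symmetric configurations. For any weights $x$, the vector $G(p(t),x)$ is $\Gamma$-invariant. It is thus given by $N-1$ real numbers, its radial components on the polygons. Moreover $\Pi V=0$ at $p(t)$. By \eqref{eq:G}, these components are nonzero multiples of the left sides of \eqref{eq:bal}, up to $O(\tau^2)$. Those equations are triangular in $x_1,\dots,x_{N-1}$. So there are locally unique weights
\[
x^\eps(t)=x(t)+O(\tau^2),\qquad x_N^\eps=1,
\]
smooth in $t\in\mathcal B$, with $G(p(t),x^\eps(t))=0$. Let $M^\eps(t)$ be the corresponding embedded minimal surface. It is invariant under $\Gamma$.

At this zero, $d_pG$ is equivariant and so preserves each $U_k$. Let $J_k(t)$ be the matrix of the bilinear form $\langle d_pG\,\cdot\,,\cdot\rangle$ on $U_k$, in the coordinates $(\alpha,\beta)$. Since $\Pi V=0$ at $p(t)$, the Hessian of $\frac14|\Pi V|^2$ there is $\frac12|\Pi\,dV|^2$. Thus
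\begin{equation}\label{eq:J}
J_k=\begin{pmatrix}\tau P_k&H_k+\tau F_k\\(H_k+\tau F_k)^T&\tau P_k'\end{pmatrix}+O(\tau^2),
\end{equation}
where $P_k$, $P_k'$ and $F_k$ are smooth in $t$ and independent of $\eps$. For $k=k_l$, the matrices $P_k$ and $P_k'$ are positive definite by Corollary \ref{cor:star}.

Put $\Delta_l(t)=\det(H_{k_l}+\tau F_{k_l})$. By Corollary \ref{cor:star}, there is $b>0$ such that, for all small $\eps$, the functions $\Delta_2,\dots,\Delta_{N-1}$ are coordinates on $\mathcal B$ whose range contains $[0,b]^{N-2}$. We denote this cube of parameters by $I\subset\mathcal B$.

\begin{lemma}\label{lem:sign}
For small $\eps$, the function $(-1)^N\det J_{k_l}$ is positive on the face $\{\Delta_l=0\}$ of $I$ and negative on the face $\{\Delta_l=b\}$.
\end{lemma}

\begin{proof}
The blocks in \eqref{eq:J} have size $N-1$. On the second face, we therefore have $\det J_{k_l}=(-1)^{N-1}b^2+O(\tau)$.

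On the first face, make orthogonal changes of $\alpha$ and of $\beta$ which turn $H_{k_l}+\tau F_{k_l}$ into a diagonal matrix $\operatorname{diag}(0,D)$. Since $H_{k_l}$ has corank at most one on $\mathcal B$, the matrix $D^{-1}$ is uniformly bounded. Let $a$ and $a'$ be the first diagonal entries of $P_{k_l}$ and $P'_{k_l}$ in the new coordinates. They are bounded below by a positive constant.

Deleting the first $\alpha$-coordinate and the first $\beta$-coordinate from $J_{k_l}$ leaves the matrix
\[
\begin{pmatrix}0&D\\D&0\end{pmatrix}+O(\tau).
\]
The deleted coordinates are coupled to the others by entries of size $O(\tau)$. So the Schur complement is $\tau\operatorname{diag}(a,a')+O(\tau^2)$, and
\[
\det J_{k_l}=(-1)^{N-2}\tau^2\bigl(aa'(\det D)^2+O(\tau)\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The Poincar\'e--Miranda theorem \cite{Kul} states that $n$ continuous functions on an $n$-cube have a common zero if, for each $i$, the $i$-th function has opposite signs on the $i$-th pair of opposite faces. By Lemma \ref{lem:sign}, there is $t\in I$ with $\det J_{k_l}(t)=0$ for all $l=2,\dots,N-1$. Let $M=M^\eps(t)$. By Proposition \ref{prop:emb}, it is complete and embedded, with finite total curvature and the stated topology.

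For each $l$, the kernel of $d_pG$ contains a nonzero vector of $U_{k_l}$. This vector is not constant on each level, because the rotation by $2\pi/m$ acts on such vectors with eigenvalues $e^{\pm2\pi i/m}$. By Proposition \ref{prop:jac}, it gives a nonzero bounded Jacobi field. The map $\varphi$ is $\Z_m$-equivariant. So the images of this field under $\Z_m$ span a plane on which the rotation has the eigenvalues $e^{\pm2\pi ik_l/m}$. All functions in this plane vanish at the ends, which are fixed by $\Z_m$.

These $r-3$ planes belong to distinct eigenvalues. The Jacobi fields of rigid motions belong to the eigenvalues $1$ and $e^{\pm2\pi i/m}$, which are different again. Hence
\[
\Nul(M)\ge4+2(r-3),\qquad\Nul_0(M)\ge3+2(r-3).\qedhere
\]
\end{proof}

\section{Symmetry breaking}

To produce surfaces with fewer symmetries, we need to know that the remaining Fourier modes are nondegenerate.

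\begin{proposition}\label{prop:other}
If $2\le k<m/2$ and $k$ is none of the $k_l$, then $\det H_k(t^*)\ne0$.
\end{proposition}

\begin{proof}
Put $\mu=\kappa(1-\kappa)$. The matrix $H_k/m$ in \eqref{eq:H} is tridiagonal. Its diagonal entries are affine in $\mu$, with leading coefficients $x_l^2$. The products of opposite off-diagonal entries are
\[
x_l^2x_{l+1}^2\,\theta_l\theta_l'\,(\theta_l\theta_l'-\mu).
\]
So its determinant is a polynomial in $\mu$ of degree $N-1$. It vanishes at $\mu=0$, since for $\kappa=0$ the constant vectors lie in the kernel. At $t^*$ it also vanishes at the $N-2$ distinct positive values of $\mu$ given by the $k_l$. It has no further roots.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
Multiply the numbers $(l-1)(2N-l)$ by a large constant and replace each by the nearest prime. By the prime number theorem, this gives distinct odd primes $k_l$ with the concavity required in Section \ref{sec:lin}. Let $m$ be a large odd multiple of their product. By Proposition \ref{prop:other}, we may choose $\mathcal B$ so small that, for small $\eps$, the matrix $J_k$ is invertible on $\mathcal B$ for every other $k$.

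For a divisor $d>1$ of $m$, let $\Gamma_d\subset\Gamma$ be generated by $\Z_d$ and conjugation. Its fixed space in $\C^E$ is the sum of the $\Gamma$-invariant vectors and the $U_k$ with $d\mid k$. So
\begin{equation}\label{eq:sys}
G(p(t)+v,x)=0,\qquad v\in\bigoplus_{d\mid k}U_k,\quad x_N=1,
\end{equation}
is a square system for $(v,x)$ with parameter $t$. It has the trivial solution $(0,x^\eps(t))$. The Jacobian there is block diagonal, and its determinant is $\prod_{d\mid k}\det J_k$ times a nonvanishing continuous factor.

Take $d=k_l$. Let $Z_l$ be the closed set of those $t\in I$ at which the trivial solution is a limit of nontrivial solutions of \eqref{eq:sys}, with parameters in $I$ tending to $t$. By the implicit function theorem, $\det J_{k_l}=0$ on $Z_l$. Along a path in $I\setminus Z_l$, the local Brouwer degree of the trivial solution is constant. By Lemma \ref{lem:sign}, no such path joins the faces $\{\Delta_l=0\}$ and $\{\Delta_l=b\}$.

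Consider the distance to $Z_l$, with a plus sign on the components of $I\setminus Z_l$ which meet the first face and a minus sign on the others. Applying the Poincar\'e--Miranda theorem to these functions, we find a point $t\in\bigcap_lZ_l$. The surface $M=M^\eps(t)$ satisfies the conclusion of Theorem \ref{thm:main}, by the proof above.

Fix $l$, and let $(p^n,x^n)\to(p(t),x^\eps(t))$ come from nontrivial solutions with $d=k_l$. By Proposition \ref{prop:emb}, they give embedded surfaces $M^n$ converging to $M$ and invariant under $\Z_{k_l}$. Suppose that, along a subsequence, their stabilizer in $\Z_m$ is a larger group $\Z_d$, with generator $a$. Then $d$ divides none of our primes, so near its trivial solutions the system \eqref{eq:sys} for $\Gamma_d$ has no others. Hence $ap^n\ne p^n$ for large $n$.

Both $(p^n,x^n)$ and $(ap^n,x^n)$ are zeros of $G$. So a subsequence of the normalized differences $(ap^n-p^n)/|ap^n-p^n|$ converges to a unit vector $\dot p\in\ker d_pG$. The two zeros define the same surface, and thus the same normal graph over each compact part of $M$. Therefore $\varphi(\dot p)=0$. By Proposition \ref{prop:jac}, $\dot p$ is constant on each level. It is also invariant under $\Z_{k_l}$, so it vanishes. This contradiction shows that the stabilizer of $M^n$ is $\Z_{k_l}$ for all large $n$.
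\end{proof}

\end{document}
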